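# Strict positivity in quantum K-theory of flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schubert structure constants of the quantum K-theory ring of a flag variety are known to have weakly alternating signs. We study when these inequalities are strict. For every flag variety we prove that the terms of a product of Schubert classes form a convex set in the affine weak order, and that no degree is skipped. For cominuscule varieties, the triples with non-zero structure constant form a convex set in the Bruhat order. We also determine the terms of any torus-equivariant product from those of the non-equivariant product. As an application, we characterize by Horn inequalities the non-zero K-theoretic Littlewood–Richardson coefficients whose upper partition has distinct parts.

## 1. Introduction

### 1.1. Positivity in quantum K-theory

Let $G$ be a simply connected semisimple complex group, let $T\subset B\subset P$ be a maximal torus, a Borel subgroup and a parabolic subgroup, and set $X=G/P$. We write $X_w$ and $X^w$, for $w\in W^X$, for the opposite Schubert varieties of dimension and codimension $\ell(w)$.

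After inverting the deformation parameters, the small quantum K-theory ring $\mathrm{QK}(X)$ of Givental and Lee [Giv00, Lee04] has a basis indexed by $\mathcal B=W^X\times H_2(X,\mathbb Z)$. For $c=(w,d)$ put
$$\mathcal O^c=q^d[\mathcal O_{X^w}],\qquad [X^c]=q^d[X^w],\qquad |c|=\ell(w)+\int_d c_1(T_X).$$
We identify $w$ with $(w,0)$. The structure constants are defined by $\mathcal O^a\star\mathcal O^b=\sum_c N_{a,b}^c\,\mathcal O^c$. We call $c$ a *term* of a product if its coefficient is non-zero.

It was conjectured in [LM06, BM11] that
$$(-1)^{|c|-|a|-|b|}\,N_{a,b}^c\ \ge\ 0. \tag{1}$$
In ordinary K-theory this is due to Buch and Brion [Buc02, Bri02]. Buch, Chaput, Mihalcea and Perrin proved (1) for minuscule varieties and quadrics [BCMP22]. It has now been established, together with its equivariant form, by Yang for $G/B$ [Yan26] and by the same four authors for all $G/P$ [BCMP26]. These theorems leave open when equality holds in (1), which is our subject.

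We use two partial orders on $\mathcal B$. Let $\Gamma_d(X_w)$ be the union of the genus zero stable curves of degree $d$ that meet $X_w$. The *Bruhat order* of [BCMP22, §7.2] is defined by
$$(w',d')\le(w,d)\iff X_{w'}\subset\Gamma_{d-d'}(X_w).$$
The affine Weyl group acts on $\mathcal B$, see §2. The *weak order* $\le_L$ is generated by the Bruhat relations $c<sc$ in which $s$ is a simple affine reflection.

**Theorem 1.1.** *Let $X$ be any flag variety, and assume that $N_{a',b'}^{c'}\ne0$.*

(a) *Let $a\ge_La'$, $b\ge_Lb'$ and $c\le_Lc'$. Then*
$$(-1)^{|c|-|a|-|b|}\,N_{a,b}^c\ >\ 0$$
*if and only if $c\ge c_0$ for some term $c_0$ of the quantum cohomology product $[X^a]\star[X^b]$.*

(b) *If $|c'|>|a'|+|b'|$, then there are $c<c'$ and $a>a'$ with $|c|=|c'|-1$ and $|a|=|a'|+1$, such that $N_{a',b'}^{c}\neq0$ and $N_{a,b'}^{c'}\ne0$.*

In particular, the terms of $\mathcal O^a\star\mathcal O^b$ form a convex set in the weak order. Their degrees $|c|$ form an interval, and the Bruhat-minimal terms are exactly the terms of $[X^a]\star[X^b]$. For the ordinary K-theory of Grassmannians, statements like (b) were derived by Buch from his Littlewood–Richardson rule [Buc02].

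In general the weak order in (a) cannot be replaced by the Bruhat order (Example 6.3). The two orders agree for cominuscule varieties, so we obtain the following strict form of [BCMP22, Thm. 1.1].

**Theorem 1.2.** *Let $X$ be cominuscule. Assume that $N_{a_0,b_0}^{c_0}$ and $N_{a_1,b_1}^{c_1}$ are non-zero. If*
$$a_0\ge a\ge a_1,\qquad b_0\ge b\ge b_1,\qquad c_0\le c\le c_1,$$
*then $(-1)^{|c|-|a|-|b|}N_{a,b}^c>0$.*

### 1.2. Equivariant products and powers of $q$

The next result says which constants in the equivariant positivity theorem of [BCMP26] are non-zero.

**Theorem 1.3.** *Let $X$ be any flag variety and $u,v\in W^X$. An element $c\in\mathcal B$ is a term of $\mathcal O^u\star\mathcal O^v$ in $\mathrm{QK}_T(X)$ if and only if $u\le c$, $v\le c$, and $c\le_Lc'$ for some term $c'$ of $\mathcal O^u\star\mathcal O^v$ in $\mathrm{QK}(X)$.*

*If $X$ is cominuscule, the powers of $q$ in the equivariant product are $q^0,q^1,\dots,q^m$, where $q^m$ is the largest power in the non-equivariant product.*

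For minuscule $X$, the last assertion together with [BCMP22, Thm. 1.3] proves the conjecture stated at the end of [BCMP22, §8.4]. The closest earlier result is the non-vanishing criterion of Anderson, Richmond and Yong for the equivariant cohomology of Grassmannians [ARY13].

### 1.3. Horn inequalities

Theorems 1.1 and 1.3 reduce non-vanishing to two problems: non-vanishing in quantum cohomology, and finding the maximal terms of a product. We do not obtain a closed description of the maximal terms in general. In the following case we get a completely explicit criterion.

For a partition $\lambda=(\lambda_1\ge\dots\ge\lambda_k\ge0)$ define $\widehat\lambda_i=\min_{j\le i}(\lambda_j+j-1)$. A subset $I=\{i_1<\dots<i_r\}$ of $\{1,\dots,k\}$ defines the partition $\kappa(I)=(i_r-r,\dots,i_1-1)$. Three subsets $I,J,K$ of the same cardinality $r$, with $1\le r\le k$, form a *Horn triple* if the Schur function $s_{\kappa(K)}$ occurs in $s_{\kappa(I)}s_{\kappa(J)}$.

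**Theorem 1.4.** *Let $N_{\lambda,\mu}^\nu$ be a structure constant of $K(\mathrm{Gr}(k,n))$ with $\nu_1>\dots>\nu_k$. Then $N_{\lambda,\mu}^\nu\ne0$ if and only if every Horn triple satisfies*
$$\sum_{i\in K}\nu_{k+1-i}\ \ge\ \sum_{i\in I}\lambda_{k+1-i}+\sum_{i\in J}\mu_{k+1-i} \tag{2}$$
*and*
$$\sum_{i\in K}\widehat\nu_i\ \le\ \sum_{i\in I}\widehat\lambda_i+\sum_{i\in J}\widehat\mu_i. \tag{3}$$

If $\lambda$ and $\mu$ also have $k$ distinct entries, then (3) reads $\sum_K\nu_i\le\sum_I\lambda_i+\sum_J\mu_i+\binom r2$.

### 1.4. Strategy of proof

By [BCMP26, Yan26] and Serre duality, $|N_{a,b}^c|$ is the dimension of a space of logarithmic top forms on a Gromov–Witten variety defined by Schubert varieties in general position. It can vanish for two reasons: the variety may be empty, or it may carry no such form.

We separate these reasons by working in the most general position for which the variety is non-empty. This idea is related to the contact-transversal intersections of [BCMP22]. We also allow the underlying $G$-bundle on $\mathbb P^1$ to be non-trivial, as in [TW03, Bel08]. Every triple $(a,b,c)$ then has an irreducible *contact locus* in the stack of parabolic bundles, and a *genus*, which counts logarithmic forms over the general point of this locus.

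The main step compares two triples that differ by one simple affine reflection. A Hecke modification maps the larger Gromov–Witten variety to an affine line, with the smaller ones as fibers. Either this map has finite image, and the genus is multiplied by a positive integer, or it is dominant, and forms restrict non-trivially to a general fiber. Theorems 1.1–1.3 follow by iterating this dichotomy.

### 1.5. Organization

Section 2 treats the two orders. Section 3 defines the contact locus and the genus, and Section 4 studies them under Hecke modifications. Section 5 relates them to structure constants. Theorems 1.1–1.3 are proved in Section 6, and Theorem 1.4 in Section 7.

## 2. Partial orders on quantum Schubert classes

Let $\Phi$ be the root system, $\Delta$ the simple roots, $\Delta_X$ the simple roots of $P$, and $Q^\vee$ the coroot lattice. We identify $W^X$ with $W/W_X$ and $H_2(X,\mathbb Z)$ with $Q^\vee/\mathbb Z\Delta_X^\vee$. Let $\varpi$ be the sum of the fundamental coweights indexed by $\Delta\smallsetminus\Delta_X$.

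By an *affine root* we mean a real root $\alpha+n\delta$ with $\alpha\in\Phi$ and $n\in\mathbb Z$. It is positive if $n>0$, or if $n=0$ and $\alpha>0$. The simple affine roots are the elements of $\Delta$ and the roots $\delta-\theta$, where $\theta$ is the highest root of a component of $\Phi$.

The affine Weyl group acts on affine roots and on $\mathcal B$. An element $x\in W$ acts by $x(w,d)=(xw,d)$, and the translation $t_\mu$, for $\mu\in Q^\vee$, acts by
$$t_\mu(\alpha+n\delta)=\alpha+(n+\langle\alpha,\mu\rangle)\delta,\qquad t_\mu(w,d)=(w,d-w^{-1}\mu).$$
See [LNSSS15] for closely related actions. For $\eta=\alpha+n\delta$ and $c=(w,d)$ we have $s_\eta=s_\alpha t_{-n\alpha^\vee}$, so
$$s_\eta c=(s_\alpha w,\ d+n\,w^{-1}\alpha^\vee).$$
Define $\langle\eta,c\rangle=\langle\alpha,w\varpi\rangle$. This pairing is invariant under the affine Weyl group, and $s_\eta c=c$ when it vanishes.

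**Lemma 2.1.** *The Bruhat order on $\mathcal B$ is generated by the relations $c<s_\eta c$, where $\eta$ is a positive affine root with $\langle\eta,c\rangle>0$.*

*Proof.* The relations with $n=0$ generate the Bruhat order on $W^X$. Those with $n>0$ hold because the $T$-stable curve through $wP$ and $s_\alpha wP$ has degree $w^{-1}\alpha^\vee$.

Conversely, let $(w',d')\le(w,d)$. As in [FW04], Borel's fixed point theorem gives a chain of $T$-stable curves of total degree at most $d-d'$ from $w'P$ to a $T$-fixed point of $X_w$. Each link gives one relation with $n=1$. It remains to obtain $(w,d)<(w,d+\gamma^\vee)$ for $\gamma\in\Delta\smallsetminus\Delta_X$. Set $\alpha=w\gamma$. If $\alpha>0$, reflect in $\alpha$ and then in $\delta-\alpha$. Otherwise reflect in $\alpha+\delta$ and then in $-\alpha$. ∎

Set $(w,d)^\vee=(w_0w,-d)$. Then $|c^\vee|=\dim X-|c|$ and $(s_{\alpha+n\delta}c)^\vee=s_{-w_0\alpha+n\delta}(c^\vee)$. Hence $c\mapsto c^\vee$ reverses both orders.

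**Lemma 2.2.** *If $X$ is cominuscule, then the Bruhat order and the weak order on $\mathcal B$ coincide.*

*Proof.* All pairings $\langle\eta,c\rangle$ lie in $\{0,\pm1\}$. Let $\eta>0$, $\langle\eta,c\rangle=1$ and $c'=s_\eta c$. We show $c\le_Lc'$ by induction on the height of $\eta$.

If $\eta$ is not simple, choose a simple affine root $\beta$ with $(\eta,\beta)>0$. Then $s_\beta\eta$ is positive and of smaller height, so $s_\beta c\le_Ls_\beta c'$. Moreover,
$$\langle\beta,c'\rangle=\langle\beta,c\rangle-\langle\beta,\eta^\vee\rangle<\langle\beta,c\rangle,$$
which forces $\langle\beta,c\rangle\ge0\ge\langle\beta,c'\rangle$. Thus $c\le_Ls_\beta c\le_Ls_\beta c'\le_Lc'$. ∎

**Lemma 2.3.** *Let $c=(w,d)$, and let $n>0$ satisfy $n\varpi\in Q^\vee$. Choose a reduced expression $t_{nw\varpi}=s_{\beta_m}\cdots s_{\beta_1}$ and set $c^{(i)}=s_{\beta_i}\cdots s_{\beta_1}c$. Then $c^{(m)}=(w,d-n\varpi)$, and for $1\le i\le m$ we have*
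$$c^{(i)}<_Lc^{(i-1)}\qquad\text{and}\qquad s_{\beta_1}\cdots s_{\beta_{i-1}}c^{(i)}<c.$$

*Proof.* The root $\eta=s_{\beta_1}\cdots s_{\beta_{i-1}}\beta_i$ is positive, and $t_{nw\varpi}\eta=\eta+n\langle\eta,c\rangle\delta$ is negative. Hence $\langle\beta_i,c^{(i-1)}\rangle=\langle\eta,c\rangle<0$. This gives both inequalities, since the left side of the second is $s_\eta c$. ∎

## 3. The genus of a Schubert problem

### 3.1. Contact loci

Set $(p_1,p_2,p_3)=(0,1,\infty)$. A *parabolic bundle* $\mathcal E$ is a principal $G$-bundle $E$ on $\mathbb P^1$ with a reduction to $B$ of each fiber $E_{p_j}$. These reductions define Schubert cells $\mathring X_w$ in the fibers of $E/P$ over the three points. Parabolic bundles form a smooth irreducible algebraic stack $\mathcal P$, locally of finite type. Those with $E$ trivial form the open substack $[(G/B)^3/G]$.

A *Schubert problem* is a triple $\tau=(c_1,c_2,c_3)\in\mathcal B^3$. Write $c_j=(w_j,d_j)$ and $d=d_1+d_2+d_3$. Let $Y_\tau(\mathcal E)$ be the quasi-projective scheme of sections $\sigma$ of $E/P\to\mathbb P^1$ of degree $d$ with $\sigma(p_j)\in\mathring X_{w_j}$ for each $j$. Here the degree is defined by $\langle\lambda,d\rangle=\deg\sigma^*(E\times^P\mathbb C_{-\lambda})$ for characters $\lambda$ of $P$. It need not be effective.

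Let $\mathcal Y_\tau$ be the stack of pairs $(\mathcal E,\sigma)$ with $\sigma\in Y_\tau(\mathcal E)$. A pair $(E,\sigma)$ is the same as a $P$-bundle of degree $d$. The stack of these is non-empty, smooth and irreducible. Indeed, this holds for the Levi quotient $L$ by [Hof10], and $\mathrm{Bun}_P\to\mathrm{Bun}_L$ is smooth with connected fibers. Over this stack, $\mathcal Y_\tau$ is a fiber bundle whose fiber is a product of three $P$-orbits in $G/B$. So $\mathcal Y_\tau$ is non-empty, smooth and irreducible, and Riemann–Roch gives
$$r(\tau):=\dim\mathcal Y_\tau-\dim\mathcal P=|c_1|+|c_2|+|c_3|-2\dim X. \tag{4}$$

**Definition 3.1.** The *contact locus* $\mathcal S_\tau\subset\mathcal P$ is the reduced closure of the image of $\mathcal Y_\tau$. We set $e(\tau)=r(\tau)+\operatorname{codim}\mathcal S_\tau$.

For general $\mathcal E\in\mathcal S_\tau$, the scheme $Y_\tau(\mathcal E)$ is non-empty and smooth of pure dimension $e(\tau)$.

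**Lemma 3.2.** *Let $\tau_n$ be obtained from $\tau$ by subtracting $n\varpi\in Q^\vee$ from one of the degrees $d_j$. Then $e(\tau_n)=0$ for large $n$.*

*Proof.* Lift $d$ to $\tilde d\in Q^\vee$, and take the $P$-bundle induced from a $T$-bundle of degree $\tilde d-n\varpi$. The normal bundle of the corresponding section is the sum of the line bundles $\mathcal O(\langle\alpha,\tilde d-n\varpi\rangle)$ over the roots with $\langle\alpha,\varpi\rangle>0$. For large $n$ it has no sections. Thus some fiber of $\mathcal Y_{\tau_n}\to\mathcal P$ has an isolated point, and the claim follows from irreducibility. ∎

### 3.2. Models

Assume that $Y=Y_\tau(\mathcal E)$ is smooth. An *arc* in $Y$ is a $\mathbb C((s))$-point of $Y$. It defines a rational section of $E/P$ over the surface $\mathbb P^1\times\operatorname{Spec}\mathbb C[[s]]$. We call the arc *bounded* if this section is regular at $(p_3,0)$, with value in $\mathring X_{w_3}$.

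**Definition 3.3.** A *model* of $Y$ is a smooth projective variety $\widetilde Y$, possibly disconnected, with a reduced simple normal crossing divisor $D$ and an identification of dense open subsets of $\widetilde Y$ and $Y$. We require that an arc in this open subset is bounded if and only if its limit in $\widetilde Y$ lies outside $D$.

**Lemma 3.4.** *Models exist. The number $h^0(\widetilde Y,K_{\widetilde Y}+D)$ is independent of the model, and it is constant for $\mathcal E$ in a dense open substack of $\mathcal S_\tau$.*

*Proof.* Let $\overline Y$ be the closure of $Y$ in the Hilbert scheme of $E/P$. Let $Y^+\subset\overline Y$ be the open set of curves that meet the fiber over $p_3$ in a single reduced point belonging to $\mathring X_{w_3}$.

A bounded arc has its limit in $Y^+$. Conversely, suppose the limit of an arc lies in $Y^+$. The closure of the rational section is proper and birational over the surface, with one point over $(p_3,0)$. By Zariski's main theorem the arc is bounded. A log resolution of $(\overline Y,\overline Y\smallsetminus Y^+)$ is therefore a model.

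Given two models, take a common log resolution. Each of its points is the limit of an arc in the common open subset, so the two boundary divisors have the same set-theoretic preimage. The space $H^0(K+D)$ is unchanged under a birational morphism of smooth projective normal crossing pairs when $D$ is replaced by its reduced preimage [Iit77]. This proves independence.

Finally, perform the construction in the relative Hilbert scheme over a smooth chart of $\mathcal S_\tau$. The general fibers of a log resolution of the total space are models, and semicontinuity gives the last claim. ∎

**Definition 3.5.** The *genus* $g(\tau)$ is the value of $h^0(K_{\widetilde Y}+D)$ for general $\mathcal E\in\mathcal S_\tau$.

If $e(\tau)=0$, then $g(\tau)$ is the number of points of $Y_\tau(\mathcal E)$, so it is positive.

## 4. Hecke modifications

### 4.1. One simple reflection

Fix $j\in\{1,2,3\}$ and a local coordinate $t$ at $p_j$. Let $\mathcal I\subset G(\mathbb C[[t]])$ be the preimage of $B$. The affine root $\alpha+n\delta$ corresponds to the root subgroup $U_{\alpha+n\delta}=\{x_\alpha(zt^n):z\in\mathbb C\}$. For a simple affine root $\beta$, let $\dot s_\beta$ represent $s_\beta$, with $\dot s_{\delta-\theta}=\dot s_\theta\,\theta^\vee(t)$. The parahoric subgroup $\mathcal I_\beta=\mathcal I\sqcup U_\beta\dot s_\beta\mathcal I$ satisfies $\mathcal I_\beta/\mathcal I\cong\mathbb P^1$.

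Let $\Lambda$ be the ind-group of maps $\mathbb P^1\smallsetminus\{p_j\}\to G$ that take values in $B$ at the other two marked points. Since $G$ is generated by root subgroups, maps $\mathbb A^1\to G$ can take arbitrary values at two points. The uniformization theorem [LS97] therefore gives $\mathcal P=[\Lambda\backslash G((t))/\mathcal I]$. We obtain a $\mathbb P^1$-bundle
$$\pi_\beta:\mathcal P\to\mathcal P_\beta=[\Lambda\backslash G((t))/\mathcal I_\beta].$$
Its fiber $L(\mathcal E)\cong\mathbb P^1$ through $\mathcal E$ parametrizes parabolic bundles that are identified with $\mathcal E$ away from $p_j$.

**Lemma 4.1.** *Let $\tau'$ be obtained from $\tau$ by replacing $c_j$ with $s_\beta c_j$.*

(a) *If $\langle\beta,c_j\rangle=0$, then $Y_\tau(\mathcal E)\cong Y_\tau(\mathcal E')$ for all $\mathcal E'\in L(\mathcal E)$.*

(b) *If $\langle\beta,c_j\rangle>0$, then $\mathcal Y_{\tau'}$ is the complement of the tautological section in the $\mathbb P^1$-bundle $\mathcal Y_\tau\times_{\mathcal P_\beta}\mathcal P\to\mathcal Y_\tau$. For each $\mathcal E'$ this gives a morphism*
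$$\phi:Y_{\tau'}(\mathcal E')\to L(\mathcal E')\smallsetminus\{\mathcal E'\}\cong\mathbb A^1$$
*whose fiber over $\mathcal E$ is $Y_\tau(\mathcal E)$. An arc in this fiber is bounded for $\tau$ if and only if it is bounded for $\tau'$.*

*Proof.* Write $w=w_j$, and let $w'$ be the first entry of $s_\beta c_j$. For a $\mathbb C$-algebra $R$, set
$$O_w(R)=\{h\in X(R[[t]]):h|_{t=0}\in\mathring X_w(R)\}.$$
This set is $\mathcal I$-stable. In a formal trivialization compatible with the $B$-reduction, it consists of the germs of sections that satisfy the condition at $p_j$.

Let $N_w$ be the unipotent group with roots $\{\alpha:\langle\alpha,w\varpi\rangle<0\}$. The map $y\mapsto ywP$ is an open immersion $N_w\to X$ that identifies $N_w\cap B$ with $\mathring X_w$. Hence $O_w$ is a free orbit of $\mathcal I_w=N_w((t))\cap\mathcal I$. This group is the completed product of the root subgroups indexed by
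$$\Psi_w=\{\eta>0:\langle\eta,c_j\rangle<0\}.$$

The reflection $s_\beta$ permutes the positive affine roots other than $\beta$. In case (a) we get $s_\beta\Psi_w=\Psi_w$, so $O_w$ is $\mathcal I_\beta$-stable. In case (b) we get $\Psi_{w'}=\{\beta\}\sqcup s_\beta\Psi_w$. Ordering the root coordinates with the direction of $\beta$ first, we obtain a bijection
$$U_\beta(R)\times O_w(R)\to O_{w'}(R),\qquad(x,h)\mapsto x\dot s_\beta h, \tag{5}$$
natural in $R$.

The cosets $x\dot s_\beta\mathcal I$ are the points of $L(\mathcal E')\smallsetminus\{\mathcal E'\}$. So (5) says that a section has position $w'$ for $\mathcal E'$ exactly when it has position $w$ for some $\mathcal E$ on this affine line, and that $\mathcal E$ is then unique. Naturality gives the same statement in families.

We next compare degrees. If $\beta\in\Delta$, the $G$-bundle and the section are unchanged. If $\beta=\delta-\theta$ and $h=ywP$ with $y\in\mathcal I_w$, then
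$$x\dot s_\beta\,y\dot w=x(\dot s_\beta y\dot s_\beta^{-1})\dot s_\theta\dot w\cdot(w^{-1}\theta^\vee)(t).$$
Thus the local frames of the two $P$-bundles differ by $(w^{-1}\theta^\vee)(t)$, and the degree changes from $d$ to $d-w^{-1}\theta^\vee$. This agrees with the action of $s_\beta$ on $\mathcal B$, in both cases (a) and (b).

The claim about arcs is clear for $j\ne3$. For $j=3$, an arc is bounded exactly when its germ in $O_w(\mathbb C((s)))$ belongs to $O_w(\mathbb C[[s]])$. Indeed, a rational function that lies in the completed local ring $\mathbb C[[s,t]]$ is regular at $(p_3,0)$, by faithful flatness. The claim now follows from the naturality of (5). ∎

**Proposition 4.2.** *With the same notation, set $\mathcal S^+=\pi_\beta^{-1}\pi_\beta(\mathcal S_\tau)$.*

(a) *If $\langle\beta,c_j\rangle\le0$, then $\mathcal S^+=\mathcal S_\tau$.*

*In the remaining parts assume that $\langle\beta,c_j\rangle>0$.*

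(b) *We have $\mathcal S_{\tau'}=\mathcal S^+$ and $|s_\beta c_j|=|c_j|+1$.*

(c) *If $\mathcal S^+\ne\mathcal S_\tau$, then $e(\tau')=e(\tau)$ and $g(\tau')=m\,g(\tau)$ for an integer $m\ge1$.*

(d) *If $\mathcal S^+=\mathcal S_\tau$, then $e(\tau')=e(\tau)+1$, and $g(\tau')>0$ implies $g(\tau)>0$.*

*Proof.* Since $\pi_\beta$ is smooth and proper, Lemma 4.1(b) and (4) give (b). Part (a) follows from Lemma 4.1(a) if the pairing is zero. If it is negative, apply (b) with $\tau$ and $\tau'$ interchanged. The claims about $e$ hold because $\mathcal S^+$ is irreducible of dimension at most $\dim\mathcal S_\tau+1$.

Let $\mathcal U\subset\mathcal S_\tau$ be a dense open substack over which the fibers $Y_\tau(\mathcal E)$ are non-empty, smooth, of pure dimension $e(\tau)$, and have models computing $g(\tau)$. Let $\mathcal E'\in\mathcal S^+$ be general and set $Y'=Y_{\tau'}(\mathcal E')$.

In case (c), both $\mathcal S_\tau$ and $\pi_\beta^{-1}\pi_\beta(\mathcal S_\tau\smallsetminus\mathcal U)$ are closed of smaller dimension than $\mathcal S^+$, so they do not contain $\mathcal E'$. Hence $L(\mathcal E')$ meets $\mathcal S_\tau$ in a finite number $m\ge1$ of points. All of them lie in $\mathcal U$ and differ from $\mathcal E'$. By Lemma 4.1(b), the smooth variety $Y'$ is the disjoint union of the corresponding $m$ fibers, with the same bounded arcs. This proves (c).

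In case (d), the locus in $\mathcal Y_{\tau'}$ where $\phi$ takes values in $\mathcal U$ is open and dense. It is therefore dense in the general fiber $Y'$. The fibers of $\phi$ over $\mathcal U$ have dimension $\dim Y'-1$, so $\phi$ is dominant on every component of $Y'$.

Choose a model $(\widetilde Y,D)$ of $Y'$ on which $\phi$ extends to a morphism to $\mathbb P^1$. Let $F$ be a general fiber, lying over $\mathcal E\in\mathcal U$. By generic smoothness and Lemma 4.1(b), the pair $(F,D|_F)$ is a model of $Y_\tau(\mathcal E)$. The line bundle $K_{\widetilde Y}+D$ restricts to $K_F+D|_F$, and a non-zero section has non-zero restriction to a general fiber. This proves (d). ∎

We order Schubert problems componentwise.

**Corollary 4.3.** *If $\tau\le_L\tau'$, then $\mathcal S_\tau\subset\mathcal S_{\tau'}$, and $g(\tau')>0$ implies $g(\tau)>0$.*

### 4.2. Going up and going down

Fix $\tau$ and $j$. We write $\mathcal S[c]$, $e[c]$ and $g[c]$ for the invariants of the problem obtained by replacing the $j$-th entry of $\tau$ with $c$.

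**Proposition 4.4.** *For every $c$ there is $c'\ge_Lc$ such that $\mathcal S[c']=\mathcal P$ and $g[c']=m\,g[c]$ with $m\ge1$.*

*Proof.* The groups $\mathcal I_\beta$ generate $G((t))$. So if $\mathcal S[c]\ne\mathcal P$, there is a simple affine root $\beta$ with $\pi_\beta^{-1}\pi_\beta(\mathcal S[c])\ne\mathcal S[c]$. Proposition 4.2(a) gives $c<_Ls_\beta c$. Now apply parts (b) and (c), and use induction on the codimension of $\mathcal S[c]$. ∎

**Proposition 4.5.** *If $e[c]>0$, there is $b<c$ with $|b|=|c|-1$ and $\mathcal S[b]=\mathcal S[c]$, such that $g[c]>0$ implies $g[b]>0$.*

*Proof.* Take the chain $c=c^{(0)}>_L\dots>_Lc^{(m)}$ of Lemma 2.3. By Lemma 3.2 we may assume that $e[c^{(m)}]=0$. Proposition 4.2 shows that some step leaves the contact locus unchanged. Let $k$ be minimal with $\mathcal S[c^{(k)}]=\mathcal S[c^{(k-1)}]$.

Define $b^{(k-1)}=c^{(k)}$, and $b^{(i-1)}=s_{\beta_i}b^{(i)}$ for $i=k-1,\dots,1$. We claim that
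$$\mathcal S[b^{(i)}]=\mathcal S[c^{(i)}],\qquad|b^{(i)}|=|c^{(i)}|-1,\qquad g[b^{(i)}]=m_i\,g[c^{(k)}]\ \text{ with } m_i\ge1.$$
This holds for $i=k-1$. Assume it for some $i\ge1$. Then
$$\pi_{\beta_i}^{-1}\pi_{\beta_i}(\mathcal S[b^{(i)}])=\mathcal S[c^{(i-1)}],$$
which is strictly larger than $\mathcal S[b^{(i)}]$ because $i<k$. Proposition 4.2(a) forces $\langle\beta_i,b^{(i)}\rangle>0$, and parts (b) and (c) give the claim for $i-1$.

Set $b=b^{(0)}$. Lemma 2.3 gives $b<c$. If $g[c]>0$, then $g[c^{(k)}]>0$ by Corollary 4.3, and hence $g[b]>0$. ∎

## 5. Structure constants as genera

To $N_{a,b}^c$ we associate the problem $\tau=(a^\vee,b^\vee,c)$, for which $r(\tau)=|c|-|a|-|b|$. The constant and the geometry depend on the three degrees only through the total degree of $\tau$. We may therefore assume that $a=u$ and $b=v$ lie in $W^X$. Write $c=(w,d)$, and let $\widetilde N_{u,v}^c\in R(T)$ be the structure constant of $\mathrm{QK}_T(X)$.

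**Theorem 5.1.** (a) *If $\mathcal S_\tau=\mathcal P$, then $N_{u,v}^c=(-1)^{r(\tau)}g(\tau)$. Otherwise $N_{u,v}^c=0$.*

(b) *We have $\widetilde N_{u,v}^c\ne0$ if and only if $u\le c$, $v\le c$ and $g(\tau)>0$.*

Part (a) reformulates the non-equivariant theorem of [BCMP26]. We prove both parts with the nef and big divisor of [BCMP26, Yan26], applied relative to the space of positions. If $d$ is not effective, then both constants vanish, $u\not\le c$, and $\mathcal S_\tau$ contains no trivial bundle. So assume that $d$ is effective.

### 5.1. The universal Gromov–Witten variety

The stack $M=\overline{\mathcal M}_{0,3}(X,d)$ is smooth and proper with normal crossing boundary [FP97]. Let $D_3$ be the reduced divisor of maps that have a node separating the third marked point from the other two. Let $\xi_w$ be the class of the ideal sheaf of $X_w\smallsetminus\mathring X_w$ in $X_w$. By [BM11, Remark 5.3] and [BCMP26, Prop. 2.2],
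$$\widetilde N_{u,v}^c=\chi_T\big(M,\ \mathcal O(-D_3)\cdot\mathrm{ev}_1^*\mathcal O^u\cdot\mathrm{ev}_2^*\mathcal O^v\cdot\mathrm{ev}_3^*\xi_w\big). \tag{6}$$

Let $Z_1,Z_2,Z_3$ be Bott–Samelson resolutions of $X^u,X^v,X_w$. The complement $\partial Z_i$ of the open cell is a simple normal crossing divisor. The classes of $\mathcal O_{Z_1}$, $\mathcal O_{Z_2}$ and $\mathcal O_{Z_3}(-\partial Z_3)$ push forward to $\mathcal O^u$, $\mathcal O^v$ and $\xi_w$ [BCMP26, Lemma 5.1].

Let $U$ be the unipotent radical of $B$, and let $T$ act on $V=U\times U$ by conjugation. Define
$$\mathcal Z=(M\times V)\times_{X^3}(Z_1\times Z_2\times Z_3),$$
where $(f,x_1,x_2)$ maps to $(x_1^{-1}\mathrm{ev}_1f,\ x_2^{-1}\mathrm{ev}_2f,\ \mathrm{ev}_3f)$. The projection $\rho:\mathcal Z\to V$ is proper. Set $S=\rho(\mathcal Z)$.

The map $\mathrm{ev}_3$ is smooth on every boundary stratum of $M$, by $G$-equivariance. For $i=1,2$, the action map $U\times Z_i\to X$ is an open part of the $G$-equivariant map $G\times^{B^-}Z_i\to X$. It is therefore smooth, and the same holds for each stratum of $\partial Z_i$. It follows that the fiber product is transverse, and that $\mathcal Z$ is smooth of dimension $\dim V+r(\tau)$, or empty. The boundaries of $M$ and of the $Z_i$ pull back to a normal crossing divisor. Let $\mathcal Z^\circ$ be its complement.

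Send $(x_1,x_2)\in V$ to the trivial bundle with flags $(x_1w_0B,\,x_2w_0B,\,B)$. This makes $V$ a $B$-torsor over an open substack of $\mathcal P$, and $\mathcal Z^\circ=\mathcal Y_\tau\times_{\mathcal P}V$. Hence $\mathcal Z$ is irreducible or empty, and $S$ is the preimage of $\mathcal S_\tau$.

**Lemma 5.2.** *The set $S$ is non-empty if and only if $u\le c$ and $v\le c$.*

*Proof.* The set $S$ is closed and $T$-stable, and a one-parameter subgroup of $T$ contracts $V$ to the identity. So $S\neq\emptyset$ if and only if some stable map of degree $d$ sends its marked points to $X^u$, $X^v$ and $X_w$. Such a map forces the $B$-stable closed set $\Gamma_d(X_w)$ to contain $X_u$ and $X_v$.

Conversely, $\Gamma_d(X_w)$ is a Schubert variety $X_y$ by [BCMP13, Cor. 3.3]. If $u,v\le c$, then $yP\in X^u\cap X^v$. A curve of degree $d$ from $yP$ to $X_w$ gives the required stable map. ∎

Let $\mathcal D\subset\mathcal Z$ be the sum of the preimages of $D_3$ and $\partial Z_3$. We claim that
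$$[R\rho_*\mathcal O(-\mathcal D)]=\widetilde N_{u,v}^c\quad\text{in }K_T(V)\cong R(T). \tag{7}$$
By transversality, the pushforward of $[\mathcal O(-\mathcal D)]$ to $M\times V$ is the product of $[\mathcal O(-D_3)]$ with the pullback of $\mathcal O^u\boxtimes\mathcal O^v\boxtimes\xi_w$. Its restriction to $M\times\{1\}$ is the integrand in (6). The isomorphism $K_T(V)\cong R(T)$ is restriction to the identity, which commutes with pushforward along $M$. This proves (7).

Theorem 5.1 follows when $S=\emptyset$, so we assume $S\neq\emptyset$ from now on.

### 5.2. Relative vanishing

Let $Z$ be the coarse space of $\mathcal Z$, and let $D\subset Z$ be the reduced image of $\mathcal D$. Étale locally, $(Z,D)$ is a finite quotient of a normal crossing pair. Hence $Z$ is $\mathbb Q$-factorial and klt, and $(Z,D)$ is log canonical [KM98, Prop. 5.20]. The sheaf $\mathcal O(-\mathcal D)$ pushes forward to $\mathcal O_Z(-D)$, which is therefore a maximal Cohen–Macaulay sheaf.

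Fix a $G$-equivariant projective embedding of $X$. A map $\mathbb P^1\to X$ of degree $d$ is given by a tuple of binary forms. Let $Q$ be the projective space of all non-zero tuples of the same degree. By [Giv96, §11], see also [BCMP26, §3], this assignment extends to a morphism $\psi:M\to Q$. The tuple $\psi(f)$ vanishes at $p_3$ exactly when $f\in D_3$. Otherwise its value at $p_3$ is $\mathrm{ev}_3(f)$.

The extremal Plücker coordinate $\lambda_w$ vanishes on $X_w$ exactly along $X_w\smallsetminus\mathring X_w$. Let $H\subset Q$ be the hyperplane of tuples $h$ with $\lambda_w(h(p_3))=0$. Its pullback $A$ to $Z$ is an effective Cartier divisor with support $D$. This divisor is $\rho$-nef. It is also $\rho$-big, since $(\rho,\psi)$ is injective on $\mathcal Z^\circ$.

We use the relative Kawamata–Viehweg theorem [KMM87, Thm. 1-2-5 and Remark 1-2-6]. It states that if $(Z,\Theta)$ is klt and $C$ is a $\mathbb Q$-Cartier Weil divisor with $C-K_Z-\Theta$ both $\rho$-nef and $\rho$-big, then $R^i\rho_*\mathcal O(C)=0$ for $i>0$. For small rational $\varepsilon>0$, the pair $(Z,D-\varepsilon A)$ is klt. We obtain
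$$R^i\rho_*\mathcal O(K_Z+D)=0\quad\text{for }i>0.$$

Set $\mathcal F=\rho_*\mathcal O(K_Z+D)$. Grothendieck duality and (7) now give
$$(\widetilde N_{u,v}^c)^*\cdot[\omega_V]=(-1)^{r(\tau)}\,[\mathcal F]\quad\text{in }K_T(V), \tag{8}$$
where $*$ denotes the dual of a virtual representation.

**Lemma 5.3.** *The sheaf $\mathcal F$ is torsion-free on $S$, of rank $g(\tau)$.*

*Proof.* Let $\widetilde Z\to Z$ be a log resolution, and let $\widetilde D$ be the reduced preimage of $D$. The discrepancies of $(Z,D)$ are at least $-1$, and they exceed $-1$ for divisors that do not lie over $D$. Hence $\mathcal F$ is the pushforward of the line bundle $\mathcal O(K_{\widetilde Z}+\widetilde D)$ along the surjection of irreducible varieties $\widetilde Z\to S$. So $\mathcal F$ is torsion-free on $S$, and its rank is $h^0(K_{\widetilde Z_x}+\widetilde D_x)$ for general $x\in S$.

It remains to show that $(\widetilde Z_x,\widetilde D_x)$ is a model of $\mathcal Z^\circ_x$. Represent an arc by a tuple $h$ of forms over $\mathbb C[[s]]$, not all divisible by $s$. The base locus of $h$ on $\mathbb P^1\times\operatorname{Spec}\mathbb C[[s]]$ contains no divisor. Therefore the rational map is regular at $(p_3,0)$ if and only if $h$ does not vanish there. It follows that the arc is bounded if and only if $h|_{s=0}\notin H$, which means that its limit lies outside $\widetilde D_x$. ∎

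*Proof of Theorem 5.1.* Part (a) follows by taking ranks on $V$ in (8).

The weights of $V$ lie in an open half-space, so the finitely generated $\mathbb C[V]$-module $H^0(V,\mathcal F)$ has finite-dimensional weight spaces. Its character is the product of $[\mathcal F]\in R(T)$ with the character of $\mathbb C[V]$. Hence $[\mathcal F]\ne0$ if and only if $\mathcal F\ne0$. By Lemma 5.3, this is equivalent to $g(\tau)>0$. Together with (8) and Lemma 5.2, this proves (b). ∎

## 6. Proofs of the main theorems

**Lemma 6.1.** *For $\tau=(a^\vee,b^\vee,c)$, we have $\mathcal S_\tau=\mathcal P$ if and only if $c\ge c_0$ for some term $c_0$ of $[X^a]\star[X^b]$.*

*Proof.* If $r(\tau)=0$, then $N_{a,b}^c$ is the structure constant of quantum cohomology. Since $e(\tau)=0$ implies $g(\tau)>0$, Theorem 5.1(a) shows that $c$ is a term of $[X^a]\star[X^b]$ exactly when $r(\tau)=0$ and $\mathcal S_\tau=\mathcal P$.

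If $\mathcal S_\tau=\mathcal P$, then $e(\tau)=r(\tau)$. Applying Proposition 4.5 to the third entry $r(\tau)$ times produces $c_0$.

For the converse, assume that $a,b\in W^X$, and let $c_0=(w',d')\le c=(w,d)$. By §5.1, for every $(x_1,x_2)\in V$ there is a stable map of degree $d'$ whose marked points lie in $x_1X^a$, $x_2X^b$ and $X_{w'}$. Since $X_{w'}\subset\Gamma_{d-d'}(X_w)$, we can attach at the third point a curve of degree $d-d'$ that meets $X_w$. Hence $S=V$ for the problem $\tau$. ∎

*Proof of Theorem 1.1.* Set $\tau'=(a'^\vee,b'^\vee,c')$. By Theorem 5.1(a), we have $\mathcal S_{\tau'}=\mathcal P$ and $g(\tau')>0$.

In part (a), the problem $\tau=(a^\vee,b^\vee,c)$ satisfies $\tau\le_L\tau'$, so $g(\tau)>0$ by Corollary 4.3. The assertion now follows from Theorem 5.1(a) and Lemma 6.1.

In part (b) we have $e(\tau')=r(\tau')>0$. Apply Proposition 4.5 with $j=3$ and with $j=1$, and then use Theorem 5.1(a). ∎

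*Proof of Theorem 1.2.* By Lemma 2.2, the three associated problems satisfy $\tau_0\le_L\tau\le_L\tau_1$. Theorem 5.1(a) gives $\mathcal S_{\tau_0}=\mathcal P$ and $g(\tau_1)>0$. Corollary 4.3 then gives $\mathcal S_\tau=\mathcal P$ and $g(\tau)>0$, and Theorem 5.1(a) applies again. ∎

*Proof of Theorem 1.3.* We use the notation of §4.2 for the third entry of $(u^\vee,v^\vee,c)$. If $g[c]>0$, then Proposition 4.4 and Theorem 5.1(a) provide a non-equivariant term $c'\ge_Lc$. If such a term exists, then $g[c]>0$ by Corollary 4.3. The first assertion therefore follows from Theorem 5.1(b).

Let $X$ be cominuscule. The first assertion excludes powers larger than $q^m$. Let $c'=(w,m)$ be a non-equivariant term, and write $\Gamma_m(X_w)=X_y$. Since $c'$ is also an equivariant term, we have $u,v\le y\le c'$. By Lemma 2.2 there is an increasing chain of simple reflections from $y$ to $c'$. Every member of this chain is an equivariant term. Each step raises the degree by at most one, because $\theta$ is a long root and the $T$-stable curves of $X$ associated with long roots are lines. ∎

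**Example 6.2.** Let $X=\mathrm{LG}(4,8)$. The product $\mathcal O^{(3,1)}\star\mathcal O^{(3,1)}$ is computed in [BCMP22, §8.5]. Its minimal terms are $\mathcal O^{(4,3,1)}$, $q\mathcal O^{(3)}$ and $q\mathcal O^{(2,1)}$, and its only maximal term is $q^2\mathcal O^{(3,1)}$. Theorem 1.2 predicts 3 terms with $q^0$, 11 terms with $q^1$ and 6 terms with $q^2$. These are exactly the twenty terms listed there.

**Example 6.3.** By Lenart's Pieri formula [Len00], the product $\mathcal O^{(2)}\cdot\mathcal O^{(2,1)}$ in $K(\mathrm{Gr}(3,7))$ has the terms $(2,2,1)$ and $(4,2,1)$. Pull this product back to the variety of complete flags in $\mathbb C^7$. The two permutations bound a Bruhat interval of length two, which has two middle elements. Only one of them, corresponding to $(3,2,1)$, indexes a class from the Grassmannian. The other is not a term. So Theorem 1.2 does not extend to all flag varieties.

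## 7. Grassmannians of type A

In this section all partitions have at most $k$ parts, and all symmetric polynomials are in $k$ variables. Let $G_\lambda$ be the symmetric Grothendieck polynomial, and set $G^+_\lambda(x)=(-1)^{|\lambda|}G_\lambda(-x)$. We use three known results.

1. There is a finite expansion $G_\lambda^+G_\mu^+=\sum_\nu|N_{\lambda,\mu}^\nu|\,G_\nu^+$. Here $N_{\lambda,\mu}^\nu$ is the structure constant of $K(\mathrm{Gr}(k,n))$ for every $n$ such that the three partitions fit in a $k\times(n-k)$ rectangle [Buc02].

2. The polynomial $G_\lambda^+$ is a non-negative combination of Schur polynomials, in which $s_\kappa$ occurs if and only if $\lambda\subset\kappa\subset\widehat\lambda$ [Len00, EY17].

3. A partition $\gamma$ is contained in a term of $s_\alpha s_\beta$ if and only if $\sum_K\gamma_i\le\sum_I\alpha_i+\sum_J\beta_i$ for every Horn triple [Ful00].

*Proof of Theorem 1.4.* Apply the third result to the complements of $\lambda$, $\mu$ and $\nu$ in rectangles with $k$ rows and $m$, $m$ and $2m$ columns, where $m$ is large. It shows that (2) holds for all Horn triples if and only if $\nu$ contains a term of $s_\lambda s_\mu$.

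Assume that $N_{\lambda,\mu}^\nu\ne0$. Then (2) follows from Theorem 1.1(b). Since there is no cancellation, $s_{\widehat\nu}$ occurs in $G_\lambda^+G_\mu^+$. It therefore occurs in $s_\alpha s_\beta$ for some $\alpha\subset\widehat\lambda$ and $\beta\subset\widehat\mu$, which gives (3).

Conversely, assume (2) and (3). By (3), there is a term $\kappa\supset\widehat\nu$ of $s_{\widehat\lambda}s_{\widehat\mu}$. Then $s_\kappa$ occurs in $G_\lambda^+G_\mu^+$, and hence in $G_{\nu'}^+$ for some $\nu'$ with $N_{\lambda,\mu}^{\nu'}\ne0$. Because the entries of $\nu$ are distinct, we have
$$\nu_i+i-1=\widehat\nu_i\le\kappa_i\le\nu_i'+i-1.$$
So $\nu\subset\nu'$. By (2), $\nu$ also contains a term of $\mathcal O^\lambda\cdot\mathcal O^\mu$. Theorem 1.2, applied to $\mathrm{Gr}(k,n)$ with $n$ large, gives $N_{\lambda,\mu}^\nu\ne0$. ∎

The assumption on $\nu$ cannot be dropped. For $k=3$, $\lambda=\mu=(1,0,0)$ and $\nu=(2,2,0)$, all the inequalities (2) and (3) hold, but $N_{\lambda,\mu}^\nu=0$.
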